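\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\plog}{\mathrm{polylog}}
\newcommand{\Split}{\textsc{Split}}

\title{Vertex-Capacitated Routing with Doubly Logarithmic Overhead}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized polynomial-time algorithm that rounds a fractional multi-commodity flow in an undirected graph with \emph{vertex} capacities to one path per commodity. It routes every commodity and exceeds each capacity by a factor of only $(\log\log n)^{O(1)}$. This yields a $(\log\log n)^{O(1)}$-approximation for vertex congestion minimization, which is within a polynomial of the known $\Omega(\log\log n/\log\log\log n)$ hardness. The result also allows edge capacities and arbitrary demands. The previous bound was the $O(\log n/\log\log n)$ of Raghavan and Thompson, which is optimal in directed graphs.
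\end{abstract}

\tableofcontents

\section{Introduction}

Routing is one of the main reasons to decompose a graph into flow-expanders. In its basic form, we are given an undirected graph and pairs $(s_i,t_i)$, and we must join every pair by a path without overloading any part of the graph. If a pair may split its flow among many paths, the problem is a linear program. The difficulty lies in choosing a single path.

\paragraph{Fractional vs.\ integral routing.}
Suppose the pairs can be routed fractionally within the capacities. By what factor must we exceed the capacities to route each pair on one path? We call this factor the \emph{overhead}. A rounding algorithm with overhead $\gamma$ gives an $O(\gamma)$-approximation for \emph{congestion minimization}.

\paragraph{Vertex and edge capacities.}
We study the version in which the vertices have capacities. It contains the edge version, as one sees by subdividing the edges. The usual reduction in the other direction replaces a vertex by a directed arc, and so it is not available in undirected graphs.

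\paragraph{Benchmark: $\Omega(\log\log n/\log\log\log n)$ is unavoidable.}
Building on \cite{AZ}, Andrews et al.\ \cite{ACGKTZ} proved that undirected congestion minimization is hard to approximate within $\Omega(\log\log n/\log\log\log n)$, unless $\mathsf{NP}\subseteq\mathsf{ZPTIME}(n^{\poly\log n})$. This holds already for edge capacities.

\paragraph{Randomized rounding, decomposition, and their limitations.}
Choosing a random flow path for each pair has overhead $O(\log n/\log\log n)$ \cite{RT}. If all flow paths have polylogarithmic length, the local lemma improves this to $O(\log\log n)$ \cite{LRS}. Neither argument uses that the graph is undirected. In directed graphs the first bound cannot be improved \cite{LRS,CGKT}.

The standard way to exploit undirectedness is to decompose the graph into expanding pieces and route inside them. Bansal, Jambulapati, and Saranurak \cite{BJS} and then Anand \cite{Anand} brought the loss of flow-expander decomposition close to $\log n$, and a loss of $\Omega(\log n)$ is unavoidable (see \cite{BJS}). Algorithms based on such decompositions achieve very low congestion, but they route only a $1/\plog$ fraction of the pairs. This is the case for edge capacities \cite{RZ,Andrews,Chuzhoy,CL} and for vertex capacities \cite{CE}. Repeating them until every pair is routed is worse than randomized rounding.

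\paragraph{State of the art: an exponential gap.}
To our knowledge, no published algorithm improves on the 1987 bound of \cite{RT} in general undirected graphs. This leaves an exponential gap to the benchmark.

\paragraph{Our result.}
We reduce the gap to a polynomial.

\begin{theorem}\label{thm:intro}
There is a randomized polynomial-time algorithm with the following guarantee. Its input is an undirected $n$-vertex graph with positive integer vertex capacities, and pairs that can be routed fractionally within these capacities. With high probability it returns a path for every pair, such that each vertex is used at most $\gamma$ times its capacity, where $\gamma=(\log\log n)^{O(1)}$.
\end{theorem}

Theorem~\ref{thm:main} extends this to arbitrary demands and to capacities on both vertices and edges. We have not tried to optimize the exponent in $\gamma$.

The algorithm uses expander decomposition only to repair rare errors of randomized rounding, and there a polylogarithmic loss is harmless. The main obstacle is that errors pile up across nested small cuts. We handle it by repeatedly spreading the routed paths and postponing the few pairs that are in the way. Section~\ref{sec:overview} explains this and credits the earlier ideas that we use.

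\section{Preliminaries}

Logarithms are base $2$, and $\lambda=\log\log n$. We assume that $n$ exceeds a large constant. We write $\plog$ for $(\log n)^{O(1)}$. A number is \emph{moderate} if it is at most $2^{O(\lambda^2)}$, so that its logarithm is $\poly(\lambda)$. All randomized steps succeed with probability $1-n^{-C}$ for a constant $C$ of our choice.

For $S\subseteq V$, let $\delta(S)$ be the set of edges leaving $S$. The \emph{load} of a vertex is its number of occurrences in a collection of walks, endpoints included. \emph{Congestion} means maximum vertex load unless we say otherwise. Given some vertex sets, the \emph{atoms} of $S$ are the classes of vertices of $S$ that lie in exactly the same sets. The proofs for this section are in Appendix~\ref{app}.

\paragraph{Rounding short paths.}
\begin{fact}\label{fact:lll}
Suppose each of at most $n$ commodities has an efficiently samplable distribution over subsets of a ground set of size $n^{O(1)}$, and each element has total probability at most $\kappa$, where $\kappa\ge1$.
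\begin{enumerate}
\item[(a)] If we draw $D=\Theta(\log n)$ samples per commodity, each element lies in at most $2\kappa D$ samples.
\item[(b)] If the subsets have size at most $\ell$, we can choose one per commodity so that each element lies in $O(\kappa+\log\ell+\lambda)$ chosen subsets.
\end{enumerate}
\end{fact}

\paragraph{Linked node-weightings.}
A \emph{node-weighting} is a function $A:V\to\mathbb R_{\ge0}$, and $A(S)=\sum_{v\in S}A(v)$. A \emph{separation} of $G[U]$ is a partition $(X,Z,Y)$ of $U$ with no edge between $X$ and $Y$. For $\psi\le1$, we say that $A$ is \emph{$\psi$-linked} in $G[U]$ if every separation satisfies
\[
|Z|\ge\psi\min\{A(X\cup Z),\,A(Y\cup Z)\}.
\]
The next two lemmas are vertex versions of well-linked decomposition and of the grouping technique \cite{CKS}.

\begin{lemma}[Decomposition]\label{lem:dec}
Let $x$ be an edge-weighting and $A_0$ a node-weighting with $x(\delta(v))\le4$ and $A_0(v)\le4$ for all $v$. Suppose all values are multiples of $1/M$. For $v\in U$, let $A_U(v)$ be $A_0(v)$ plus the weight of the edges from $v$ to $V\setminus U$. Given $S$ with $a=A_S(S)$, we can find $Z\subseteq S$ with $|Z|\le a$ such that $A_U$ is $\psi$-linked in $G[U]$ for every component $U$ of $G[S\setminus Z]$. Here $1/\psi=O(\log^2(aM+2))$.
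\end{lemma}

\begin{lemma}[Grouping]\label{lem:group}
Let $G[U]$ be connected, and let $A$ be $\psi$-linked in it, with values that are multiples of $1/M$ for $M=n^{O(1)}$. We can partition $U$ into at most $\max\{1,A(U)\}$ \emph{groups}, each of $A$-weight $O(1/\psi)$, with the following property. For $L\ge1$, every node-weighting that gives each group weight at most $L$ is $\psi/(3L)$-linked in $G[U]$.
\end{lemma}

\paragraph{Layerings.}
A \emph{layering} of $U$ assigns to each $v\in U$ a nonempty interval $J(v)$ of integers, so that adjacent vertices receive intersecting intervals. \emph{Layer} $j$ consists of the vertices with $J(v)=\{j\}$. A vertex in no layer is a \emph{wall}. A wall \emph{spans} the \emph{gap} $(j,j+1)$ if $J(v)$ contains both $j$ and $j+1$. The \emph{width} of the layering is the largest number of walls that span one gap. In a layering of width $y$, the neighbors of a layer are at most $2y$ walls.

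\section{Routing Algorithm}

Our main result in full generality is the following.

\begin{theorem}\label{thm:main}
Consider an undirected $n$-vertex graph, commodities with demands $d_i>0$, and a fractional routing of them. For a vertex or edge $a$, let $F(a)$ be the flow through $a$, and let $d_{\max}(a)$ be the largest demand whose flow uses $a$. In randomized polynomial time we can find one path per commodity so that the total demand through each $a$ is at most
\[
(\log\log n)^{O(1)}\cdot\bigl(F(a)+d_{\max}(a)\bigr).
\]
\end{theorem}

Theorem~\ref{thm:intro} is the case $d_i=1$. To approximate minimum congestion under capacities $c(a)$, guess the optimum $\kappa$. Solve the flow LP in which commodity $i$ may use only the elements with $d_i\le\kappa c(a)$, and apply Theorem~\ref{thm:main}.

Until the end of Section~\ref{sec:correct} we work with a \emph{unit instance}. It has at most $n$ commodities, each with $s_i\ne t_i$ and demand $1$, and a fractional routing of congestion at most $1$.

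\paragraph{Organization.}
Section~\ref{sec:alg} describes the algorithm, and Section~\ref{sec:overview} explains it informally. Section~\ref{sec:valid} shows that it is well defined, and Section~\ref{sec:correct} proves Theorem~\ref{thm:main}. The subroutines are built in Sections~\ref{sec:sub} and~\ref{sec:core}.

\subsection{Algorithm Description}\label{sec:alg}

Set $p=\log^{-2}n$, $\sigma=\lceil\lambda^4\rceil$ and $\theta=\lceil\lambda^8\rceil$.

\paragraph{Sampled paths and regions.}
By Fact~\ref{fact:lll}(a), we give each commodity $D=\Theta(\log n)$ paths of weight $1/D$, with congestion at most $2$. Delete the edges that lie on none of these paths, and let $x(e)$ be the weight on $e$. Then $x(e)\ge1/D$ and $x(\delta(v))\le4$, so the maximum degree is $\Delta=O(\log n)$.

Each commodity \emph{keeps} some of its paths, and their weight will always be at least $1/2$. It also has a \emph{region} $U_i\subseteq V$, which contains its kept paths and will contain its walk. The \emph{ply} is the largest number of regions that contain one vertex. Initially all paths are kept and $U_i=V$.

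The algorithm runs in \emph{passes}. A pass routes some commodities and \emph{defers} the others, with smaller regions, to the next pass. Loads are counted separately in each pass. We let $w\ge1$ bound $|\delta(U_i)|$ at the start of the pass; it will always be moderate.

\paragraph{Clusters.}
A pass refines a partition of $V$ into \emph{clusters}, starting from $\{V\}$. A commodity that is neither routed nor deferred is \emph{waiting}, and its kept paths lie in one cluster. When this cluster is partitioned, the commodity loses the paths that leave the new cluster of its source. A cluster is \emph{active} if it holds a waiting commodity.

For $v\in S$, let $b_S(v)$ be the number of edges from $v$ to $V\setminus S$, plus the number of endpoints of routed commodities at $v$. The \emph{interface} of $S$ is $b(S)=b_S(S)$.

\paragraph{Three subroutines.}
The first subroutine routes pairs whose ends are linked, and confines the heavy loads to walls.

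\begin{lemma}[Spreading]\label{lem:spread}
Consider $N$ pairs of vertices in $U$, and integers $\kappa,\theta\ge1$. Let $\ell=\log(N+2)$. Suppose the node-weighting that counts the ends of the pairs is $(1/\kappa)$-linked in $G[U]$. Then we can find walks in $G[U]$ that join the pairs, and $O(\ell^2)$ layerings of $U$ of width at most $\lfloor N/\theta\rfloor$, such that:
\begin{enumerate}
\item every vertex has load $O(\ell^3\kappa)$;
\item every vertex that is a wall in none of the layerings has load $O(\ell^3\theta)$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Batch]\label{lem:batch}
Suppose a moderate number of commodities each have kept paths of weight at least $1/4$ inside $S$. Then we can route each of them inside $S\cap U_i$, with total congestion $\poly(\lambda)$.
\end{lemma}

\begin{lemma}[Splitting]\label{lem:split}
Let $S$ be a cluster and $\mu$ a node-weighting with $\mu(S)>0$. There is a procedure $\Split(S,\mu)$ that partitions $S$ and routes some of its waiting commodities inside $S\cap U_i$, with congestion $\poly(\lambda)$, such that:
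\begin{enumerate}
\item every commodity that still waits loses weight less than $p$;
\item every part has at most $Q$ edges to the rest of $S$, and contains at most $Q$ endpoints of newly routed commodities;
\item every active part $U$ has $\mu(U)\le\mu(S)/2$.
\end{enumerate}
Here $Q=\plog$ has one value in the first pass and another in all later passes.
\end{lemma}

\paragraph{One pass.}
The pass runs rounds $\tau=1,2,\dots$ until no cluster is active. Every walk has a \emph{birth round}. If $2^\nu$ is the largest power of two dividing $\tau$, then the walks born in rounds $\tau-2^\nu+1,\dots,\tau$ are \emph{due} in round $\tau$. The integer $L=\poly(\lambda)$ is fixed in Section~\ref{sec:valid}. Round $\tau$ has four steps.

\begin{enumerate}
\item \textbf{(Shrink.)} While some active cluster $S$ has $b(S)>5Q$, call $\Split(S,b_S)$. Then call $\Split$ once on every active cluster, with $\mu$ counting the sources of its waiting commodities. The new walks are born in round $\tau$.

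\item \textbf{(Decompose.)} For each active cluster $S$, form the atoms of $S$ with respect to the regions of the due walks that meet $S$. Apply Lemma~\ref{lem:dec} to each atom. Here the weight of an edge is its number of traversals by due walks, divided by $L$, and $A_0(v)$ is the number of endpoints of due walks at $v$, divided by $L$.

The removed vertices become singleton clusters, and the components become clusters. The waiting commodities that would lose weight at least $p$ are first routed inside $S$ by Lemma~\ref{lem:batch}. Their walks are born in round $\tau+1$.

\item \textbf{(Respread.)} Process the components $U$ from Step 2 one at a time. For each of the $N$ due walks that meet $U$, take its first and last vertex in $U$. Join these pairs by Lemma~\ref{lem:spread}, and substitute the new walks for the old portions between these vertices. Let $y=\lfloor N/\theta\rfloor$.

\item \textbf{(Protect.)} Take the layerings of $U$ in turn. For each active cluster $S'\subseteq U$, restrict the layering to $S'$ and defer the following commodities:
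\begin{enumerate}
\item[(a)] those whose source is a wall;
\item[(b)] in each layer, those with source there that have weight at least $1/\sigma$ leaving the layer;
\item[(c)] in each layer, among the others with source there, the $8\sigma y$ that have so far lost the most weight in Step 4 of this pass (all of them, if there are fewer).
\end{enumerate}
Then replace $S'$ by its layers and its walls, with each wall as a singleton.

Let $i$ be a deferred commodity. Call a gap \emph{busy} for $i$ if its kept paths that contain a wall spanning this gap have weight at least $1/\sigma$. Let $I_i$ be the smallest interval that contains $J(s_i)$ and all busy gaps. The new region of $i$ is
\[
U_i\cap\{v\in S':J(v)\subseteq I_i\},
\]
and $i$ keeps the paths inside it.
\end{enumerate}

\subsection{High-level Explanation of the Algorithm}\label{sec:overview}

Nothing in this section is used in the proofs.

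\paragraph{Warm-up: a graph without small cuts.}
Suppose all sets of polylogarithmic size expand, and all larger sets have a large boundary. After randomized rounding, a vertex has load above $O(\lambda)$ with probability only $1/\plog$. We cut the paths around such vertices. The missing segments form a demand so sparse that we can afford the polylogarithmic losses of expander routing. This is Section~\ref{sec:core}. It uses the idea of Rao and Zhou \cite{RZ} of sampling a well-connected graph into many disjoint copies.

Following Andrews \cite{Andrews} and Chuzhoy \cite{Chuzhoy}, we reach this case by contracting linked sets with polylogarithmic boundary. Routing through such a set costs only $\poly(\lambda)$. With vertex capacities, a boundary vertex may have many neighbors that each carry very little flow. The groups of Lemma~\ref{lem:group} are the units on which we control the rounded load.

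\paragraph{Reality: nested small cuts.}
The contracted sets contain commodities of their own, so we must recurse, to depth $\log n$. Every level sends paths through the levels below it. These loads can add up, and this is exactly how the directed lower bound works.

\paragraph{Spreading and protecting.}
In an undirected graph, paths that cross a cluster can be spread out. After $N$ paths are spread as far as possible, the loads above $\theta$ are confined to a chain of cuts of size $N/\theta$. We remove these walls, so they are never loaded again in this pass. (Bojańczyk and Pilipczuk \cite{BP} split requests over two paths in a tree decomposition in a similar spirit.)

Some waiting commodities need the walls, but only about $\sigma N/\theta$ per layer, and we defer them. Rule (c) is the greedy strategy for the cup game \cite{DS}. It stops many small losses from adding up.

\paragraph{Why few passes suffice.}
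The schedule of due walks is the logarithmic method of Bentley and Saxe \cite{BS}. Each walk is respread $O(\lambda)$ times, and only inside its own region. So the commodities deferred at a vertex can be charged to the regions that contain it, and the ply halves in each pass. The first pass brings the ply down to $\plog$. Hence $O(\lambda)$ passes suffice, and their congestions simply add.

\subsection{Validity of the Algorithm}\label{sec:valid}

Fix a pass in which $w$ is moderate and all kept weights start at $3/4$ or more. The last call in Step 1 halves the number of waiting commodities per cluster. So there are at most $h=\lfloor\log n\rfloor+1$ rounds. We use the following bounds.
\begin{itemize}
\item $N_0=14Q\log n$.
\item For $N\le N_0$, Lemma~\ref{lem:spread} gives at most $r=O(\lambda^2)$ layerings, and its factor $O(\ell^3)$ is at most $\alpha_1=O(\lambda^3)$.
\item $\alpha_0=\poly(\lambda)$ bounds the congestion of one call of Lemma~\ref{lem:batch} or Lemma~\ref{lem:split}.
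\item $t=O(\lambda^2)$ bounds the number of nested calls in Step 1, as we show below.
\end{itemize}
Set $L=\lceil(\log h+1)\alpha_1\theta+(t+1)\alpha_0\rceil$. Then $L\le\log n$.

\begin{prop}\label{prop:load}
At the start of Step 2, every active cluster has interface at most $7Q$, is met by at most $N_0$ walks, and has load at most $L$ on each vertex. Every cluster formed has at most $w\cdot\plog$ boundary edges. All walks stay in their regions, and the congestion of the pass is $\poly(\lambda)$.
\end{prop}

\begin{proof}
We use induction on the round, with the added claim that a round starts with interfaces at most $w\cdot\plog$.

\emph{Step 1.} A call of $\Split$ raises the interface by at most $2Q$. With $\mu=b_S$ and $b(S)>5Q$, each active part has interface at most $b(S)/2+2Q\le0.9\,b(S)$. So there are $O(\lambda^2)$ nested calls, and the final interface is at most $7Q$.

The binary expansion of $\tau-1$ divides the earlier rounds into at most $\log h+1$ blocks. The walks of a block were due together in its last round. After that round, their load was at most $\alpha_1\theta$ in every cluster that remained active, because all walls had been removed. They have not been due since. The walks born in round $\tau$ add at most $(t+1)\alpha_0$. So the load is at most $L$.

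A walk that meets $S$ has an endpoint in $S$ or crosses $\delta(S)$. Each edge of $\delta(S)$ is traversed at most $2L$ times. So at most $2L\cdot b(S)\le N_0$ walks meet $S$.

\emph{Step 2.} The weights satisfy the hypothesis of Lemma~\ref{lem:dec}, since loads are at most $L$. At most $N_0w$ edges join different atoms. So the total weight and the number of removed vertices are $O(N_0w)$, and $1/\psi=\poly(\lambda)$. The batch has $O(N_0w/p)$ commodities. The new interfaces are therefore at most $w\cdot\plog$.

\emph{Step 3.} A substitution in $U$ only deletes portions of walks outside $U$. The first or last vertex of a walk in $U$ is an endpoint of the walk, or an end of a traversed edge of $\delta(U)$. So at most $L\cdot A_U(v)$ ends lie at $v$, and Lemma~\ref{lem:spread} applies with $\kappa=\lceil L/\psi\rceil$.

The set $U$ lies in an atom, so it is contained in the region of every due walk that meets it. Hence walks stay in their regions. Every load is now at most $L+\alpha_0+\alpha_1\lceil L/\psi\rceil=\poly(\lambda)$.

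\emph{Step 4.} Each layering adds at most $2\Delta N_0$ to an interface. Inactive clusters receive no load in later rounds.
\end{proof}

\begin{prop}\label{prop:loss}
Every commodity loses weight $O(\lambda^{-3})$ in the pass.
\end{prop}

\begin{proof}
Steps 1 and 2 cost at most $h(t+1)p=O(\lambda^2/\log n)$ in total.

Deferral costs less than $2/\sigma$. Indeed, a path that leaves the new region contains a wall spanning one of the two gaps just outside $I_i$, and these gaps are not busy.

Let $c_i$ be the weight that a waiting commodity has lost in Step 4. For a cluster $S$, let $\Psi(S)=\sum_i(e^{\sigma c_i}-1)$, summed over its waiting commodities. Steps 1 and 2 do not increase $\Psi$ as we pass from a cluster to a part.

Consider a layer in Step 4. Every path leaving it meets one of $2y$ walls, so these paths have total weight at most $4y$. Suppose some commodity in the layer continues to wait. Let $\omega$ be the largest value of $e^{\sigma c_i}$ among such commodities, before the step. Each of them loses less than $1/\sigma$, so together they raise $\Psi$ by at most $2\sigma\omega\cdot4y$. Rule (c) lowers $\Psi$ by at least $8\sigma y(\omega-1)$. The net increase is at most $8\sigma y$.

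Hence $\Psi\le hr\cdot8\sigma N_0=\plog$ at all times, which gives $c_i=O(\lambda/\sigma)$.
\end{proof}

\subsection{Correctness}\label{sec:correct}

\begin{lemma}\label{lem:count}
When a layering is applied to a cluster $S'$, each integer lies in at most $16\sigma y$ of the intervals $I_i$. Each new region has at most $w\cdot\plog$ boundary edges.
\end{lemma}

\begin{proof}
A path from $s_i$ that spans a gap also spans all gaps between it and $J(s_i)$. The gaps inside $J(s_i)$ are spanned by every path of $i$. So every gap inside $I_i$ is busy for $i$.

If $j\in I_i$, then either $I_i=\{j\}$ or one of the two gaps next to $j$ is busy. In the first case $s_i$ lies in layer $j$, where rules (b) and (c) defer at most $4\sigma y+8\sigma y$ commodities. For the second case, the walls spanning a gap carry weight at most $2y$, so the gap is busy for at most $2\sigma y$ commodities.

The new region has at most $w+|\delta(S')|+2y\Delta$ boundary edges.
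\end{proof}

\begin{lemma}\label{lem:ply}
After the first pass, the ply of the deferred commodities is at most $c_1=16\sigma hrN_0=\plog$. Every later pass halves the ply.
\end{lemma}

\begin{proof}
Fix a vertex $v$. Let $N_\tau$ be the number of due walks that meet the component of $v$ in Step 3 of round $\tau$, or $0$ if $v$ is in no such component. By Lemma~\ref{lem:count}, at most $16\sigma r\sum_\tau N_\tau/\theta$ new regions contain $v$. Since $N_\tau\le N_0$, the first claim follows.

Suppose a later pass starts with ply $c$. The region of each walk counted by $N_\tau$ contains $v$. A walk is due in at most $\log h+1$ rounds, one for each dyadic interval containing its birth round. So $\sum_\tau N_\tau\le c(\log h+1)$, and the new ply is $O(\lambda^7)\,c/\theta\le c/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider first a unit instance. By Lemma~\ref{lem:ply}, no commodity remains after $O(\lambda)$ passes. Each pass multiplies $w$ by a fixed power of $\log n$, so $w$ stays moderate. The total weight lost by a commodity is $O(\lambda^{-2})<1/4$. Thus the assumptions of Section~\ref{sec:valid} hold in every pass. The total congestion is some $\gamma=\poly(\lambda)$.

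In general, subdivide the edges, so that only vertex loads matter. Decompose the flow into paths, and pass to a basic solution on these paths with no larger loads. Only $O(n^2)$ commodities remain split. The others already have paths, and they load $v$ by at most $F(v)$.

Consider the split commodities with demand in $(2^{j-1},2^j]$. Let $y_j(v)$ be the sum, over these commodities, of the fraction of their flow that passes through $v$. Replace $v$ by $\lceil y_j(v)\rceil$ copies, and join all copies of adjacent vertices. Give each commodity two new endpoints, adjacent to the copies of $s_i$ and of $t_i$ respectively. This is a unit instance of size $n^{O(1)}$.

Its solution projects to paths that use $v$ at most $\gamma\lceil y_j(v)\rceil$ times. Summing over $j$, the load on $v$ is at most
\[
\gamma\sum_j2^j\lceil y_j(v)\rceil\le\gamma\bigl(2F(v)+4d_{\max}(v)\bigr).\qedhere
\]
\end{proof}

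\section{The Three Subroutines}\label{sec:sub}

\subsection{Spreading}

\begin{proof}[Proof of Lemma~\ref{lem:spread}]
Treat the $2N$ ends as distinct tokens, and play the cut-matching game \cite{KRV} on them. The cut player adaptively names $O(\ell^2)$ bisections. Whatever perfect matchings we answer with, their union has edge expansion $\Omega(1)$ with constant probability. In such a graph, the $N$ pairs can be joined by paths that use each edge $O(\ell)$ times \cite{LR,RT}. We can check this outcome and repeat on failure.

It therefore suffices to answer each bisection $(T_1,T_2)$ with $N$ paths and one layering of width at most $N/\theta$. The load $f(v)$ of these paths should be at most $\kappa$ everywhere, and at most $\theta$ off the walls.

\paragraph{An initial flow.}
Replace each vertex by an arc $v^-\to v^+$ of capacity $\kappa$. Replace each edge $uv$ by uncapacitated \emph{edge arcs} $u^+\to v^-$ and $v^+\to u^-$. Tokens of $T_1$ enter at $v^-$, and tokens of $T_2$ leave at $v^+$.

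A minimum cut corresponds to a separation $(X,Z,Y)$ and has value $\kappa|Z|+|T_1\cap Y|+|T_2\cap X|$. The quantity $N-|T_1\cap Y|-|T_2\cap X|$ is at most the number of tokens in $X\cup Z$, and at most the number in $Y\cup Z$. By linkedness it is at most $\kappa|Z|$. So there is an integral flow of value $N$.

\paragraph{Improving the flow.}
Form a digraph with all edge arcs, the reverse of every arc that carries flow, and the arcs $v^-\to v^+$ with $f(v)<\theta$. Suppose $f(v)>\theta$ and this digraph has a path from $v^-$ to $v^+$. Push one unit along the path and cancel one unit on the arc of $v$. This decreases $\sum_u\max\{0,f(u)-\theta\}$, and any load that it increases stays at most $\theta$. Repeat while possible.

\paragraph{The layering.}
Number the strong components so that the number $\pi$ does not decrease along arcs. Let $J(v)=[\pi(v^+),\pi(v^-)]$ if $f(v)>0$, and $J(v)=\{\pi(v^-)\}$ otherwise. In both cases $\min J(v)\le\pi(v^+)$ and $\max J(v)=\pi(v^-)$. The edge arcs then show that adjacent vertices have intersecting intervals.

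Every vertex with $f(v)>\theta$ is a wall, and every wall has $f(v)\ge\theta$. Along arcs that carry flow, $\pi$ never increases. So at most $N$ units cross any gap, and at most $N/\theta$ walls span it. Finally, decompose the flow into paths and discard cycles.
\end{proof}

\subsection{Batches}

\begin{proof}[Proof of Lemma~\ref{lem:batch}]
Work in $G[S]$, and form the atoms with respect to the regions of the batch. Apply Lemma~\ref{lem:dec} to each atom, with the weights $x$ and with $A_0$ counting the endpoints of the batch. The total weight is moderate. Group each component by Lemma~\ref{lem:group}. The removed vertices and the groups of positive weight are moderate in number.

Scale the paths inside $S$ of each commodity to total weight $1$. Traverse each path, and on entering a component, jump to the last vertex of the path in that component. Record the removed vertices that remain on the path, the groups of entry, and the groups of exit. A removed vertex is recorded with total probability $O(1)$. A group is recorded with total probability $O(1/\psi)$.

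By Fact~\ref{fact:lll}(b), we can choose one path per commodity so that each item is recorded $\poly(\lambda)$ times. By Lemma~\ref{lem:group}, the entries and exits in each component are $1/\poly(\lambda)$-linked. Join them by Lemma~\ref{lem:spread}. Every component visited by commodity $i$ lies in an atom, and hence in $U_i$.
\end{proof}

\subsection{Splitting in the First Pass}

In the first pass all regions equal $V$. We use the following theorem, which is proved in Section~\ref{sec:core}. Let $\phi_0=\log^{-4}n$.

\begin{theorem}\label{thm:core}
There is $q=\plog$ with the following property. Let $G$ be a multigraph with at most $n$ vertices and maximum degree at most $\log^2n$. Suppose at most $n$ unit demands are routed fractionally with congestion $\kappa=\poly(\lambda)$. Then we can find either an integral routing with congestion $O(\kappa+\lambda)$, or a \emph{violating set}, meaning a set $X$ with
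\[
|\delta(X)|<\phi_0\min\{|X|,|V\setminus X|,q\}.
\]
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:split} for the first pass]
Work in $G[S]$. We maintain a family of disjoint connected \emph{pieces}, initially empty. Each piece $U$ has $\mu(U)\le\mu(S)/2$ and $|\delta(U)|\le q$. Its weighting $A_U$, defined from $x$ with $A_0=0$, is $\psi$-linked with $1/\psi=O(\lambda^2)$. The final partition consists of the pieces and of all other vertices as singletons.

\paragraph{The contracted graph.}
Group each piece by Lemma~\ref{lem:group}. Contract each group to a vertex, and delete the edges inside pieces. Join the groups of each piece by a constant-degree graph of edge expansion at least $1$. Discard isolated vertices, and call the result $G'$. Since $x(e)\ge1/D$, its degrees are $O(D/\psi)\le\log^2n$.

Call a waiting commodity \emph{global} if more than $1/4$ of weight lies on kept paths that are not inside a single piece. Scale these paths to total weight $1$.

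Consider the endpoints of global commodities that lie in a piece $U$. Their paths carry them to the boundary of $U$ with congestion $O(1)$, and at most $4A_U(v)$ arrives at each vertex $v$. By flow integrality, we can move these endpoints along paths in $G[U]$ with congestion $O(1)$, so that each group receives $O(1/\psi)$ of them.

The global commodities now define an instance in $G'$. Their visits to a piece form a demand between its groups, of total $O(1/\psi)$ per group. The expander of the piece has $O(q)$ vertices, so it routes this demand with congestion $O(\lambda/\psi)$ \cite{LR}. Apply Theorem~\ref{thm:core} to $G'$ with $\kappa=O(\lambda^3)$.

\paragraph{If we get a violating set.}
Let its cut have $d$ edges. Then $d<\phi_0q$, and both sides have more than $d/\phi_0$ vertices. Move the groups of each piece to the side that holds most of them. By expansion, at most $d$ groups move. The new cut has $b\le2d\log^2n$ edges, and both sides have more than $d/\phi_0-d$ vertices.

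Let $X'$ be the set of original vertices on the side with smaller $\mu$. Replace the pieces inside $X'$ by the components obtained by applying Lemma~\ref{lem:dec} to $X'$. This removes $O(b)$ vertices, and the components have total weight $O(b)$. At most $O(\Delta b)$ edges leave components.

Thus $X'$ now contributes $O(\Delta b)=O(d\log^3n)$ vertices to $G'$, which is fewer than before. Each new piece has at most $q$ boundary edges. We restart with the new pieces. This happens at most $n$ times.

\paragraph{If we get a routing.}
Each visit of a path to a piece gives a pair of vertices in that piece, and each group contains $O(\lambda^3)$ ends. Join these pairs by Lemmas~\ref{lem:group} and~\ref{lem:spread}. This routes all global commodities with congestion $\poly(\lambda)$.

Any other commodity has weight at least $1/4$ inside one piece. If it would lose weight at least $p$, we route it inside that piece by Lemma~\ref{lem:batch}. Every routed commodity with an endpoint in a piece $U$ has weight at least $p$ crossing $\delta(U)$, so there are $O(q/p)$ of them. The lemma holds with $Q=O(q/p)$.
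\end{proof}

\subsection{Splitting in Later Passes}

\begin{proof}[Proof of Lemma~\ref{lem:split} for later passes]
The clusters of the first pass form a rooted tree, and each has $\plog$ boundary edges. Each remaining commodity was deferred at some cluster $S'$ of this tree. There it received the region $R_i=\{v\in S':J(v)\subseteq I_i\}$, which is a union of children of $S'$. Its current region lies inside $R_i$.

Extend $\mu$ by zero outside $S$. Let $S^*$ be the deepest cluster of the tree with $\mu(S^*)>\mu(S)/2$. Partition $V$ into $V\setminus S^*$ and the following subsets of $S^*$.
\begin{itemize}
\item If $S^*$ is a leaf, take its vertices as singletons.
\item If $S^*$ was divided by a layering, choose $j$ so that the sets $\{v:\max J(v)<j\}$ and $\{v:\min J(v)>j\}$ each have $\mu$-weight at most $\mu(S)/2$. Take these two sets, layer $j$, and the remaining walls as singletons.
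\item Otherwise, take the children of $S^*$.
\end{itemize}
Every part has $\plog$ boundary edges. Every part that is not a singleton has $\mu$-weight at most $\mu(S)/2$.

A set $R_i$ can meet two parts in only two ways. It may have been defined at a proper ancestor of $S^*$ and contain $S^*$. Or it may have been defined at $S^*$, with $j\in I_i$. By Lemmas~\ref{lem:ply} and~\ref{lem:count}, each case covers at most $c_1$ commodities.

Route those of them that wait in $S$ by Lemma~\ref{lem:batch}, and intersect the partition with $S$. The other commodities lose nothing. The resulting $Q$ depends only on the bounds from the first pass.
\end{proof}

\section{Locally Expanding Case}\label{sec:core}

This section proves Theorem~\ref{thm:core}, and $\Delta$ now denotes $\log^2n$. Every parameter below is bounded by a power of $\log n$ that does not depend on $q$. We choose $q$ last, as a sufficiently large power of $\log n$.

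If $|V|\le2q$, Fact~\ref{fact:lll}(b) gives the routing. If $G$ is disconnected, a component is violating. So assume that neither holds.

We use Janson's form of Hoeffding's inequality \cite{Janson}. Suppose $N$ indicator variables have a dependency graph of maximum degree less than $d$. Then their sum deviates from its mean by at least $a$ with probability at most $2\exp(-2a^2/(dN))$.

\subsection{Routing Sparse Demands}

\begin{lemma}\label{lem:backbone}
There is $\varepsilon=1/\plog$ such that we can find either a violating set or the following structure:
\begin{itemize}
\item a partition of $V$ into connected \emph{blobs} of size at most $z'=\plog$;
\item a laminar family $\mathcal S$ of vertex sets, with each vertex in $O(\log n)$ of them, and with $|\delta(S)|\ge\sqrt q$ for all $S\in\mathcal S$.
\end{itemize}
Moreover, consider any pairs with at most one end per blob, such that each $S\in\mathcal S$ separates at most $\varepsilon|\delta(S)|$ of them. These pairs can be routed with congestion $O(\lambda)$.
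\end{lemma}

\begin{proof}
Let $\phi=\phi_0/\log^2n$. A \emph{hub} is a set of at least $q$ vertices that induces a graph of edge expansion at least $\phi$.

\paragraph{Hubs.}
Start with no hubs. Try to send one unit from every vertex outside the hubs to the hubs, with at most $2/\phi_0$ on each edge. If this fails, we get a set $Y$ disjoint from the hubs with $|\delta(Y)|<\phi_0|Y|/2$.

By expander decomposition with unit node weights \cite[Theorem 3.1]{BJS}, we can delete at most $\phi_0|Y|/4$ edges of $G[Y]$ and obtain parts of edge expansion at least $\phi$. Some part $P$ has $|\delta(P)|<\phi_0|P|$. If $|P|<q$, it is violating. Otherwise add it as a hub and try again. Eventually the flow exists.

\paragraph{Blobs, pads and ramps.}
Consider the lazy walk in a hub that takes each edge with probability $1/(2\Delta)$. By Cheeger's inequality, after $z_0=O(\Delta^2\phi^{-2}\log n)$ steps all its transition probabilities are within a factor $2$ of uniform. Let $z=\lceil3\Delta(\Delta+1)z_0/\phi_0\rceil$ and $z'=(\Delta+1)z$.

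Using spanning trees, partition $V$ into connected blobs of size between $z$ and $z'$. In the same way, partition each hub into connected \emph{pads} of size between $z_0$ and $(\Delta+1)z_0$.

Let each blob send one unit, spread evenly over its vertices. A hub vertex keeps its share, and any other vertex forwards its share along the flow above. Each vertex carries at most $1$, each pad receives at most $1$, and each hub receives at least $q/z'$.

By flow integrality, there are vertex-disjoint paths, called \emph{ramps}, that join the blobs to distinct pads. Each hub receives at least $\lfloor q/z'\rfloor$ of them.

Let $H$ be the multigraph obtained from $G$ by merging, for each hub, all blobs whose ramps end there. Each node of $H$ represents at least $q/(2\Delta+2)$ vertices. So a cut of $H$ with fewer than $\sqrt q$ edges gives a violating set. Assume there is none.

\paragraph{The family $\mathcal S$.}
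By \cite{HHR}, we can find a laminar family $\mathcal S$ of proper subsets of the nodes of $H$, of depth $O(\log n)$, with the following property. Any demand that sends at most $|\delta(S)|$ across each $S\in\mathcal S$ is routable in $H$ with edge congestion $\beta=O(\log^3n)$. We view these sets as subsets of $V$.

\paragraph{Disjoint copies of $H$.}
Let $\Gamma=\Delta z'$ and $\rho=\lceil\log^{25}n\rceil$. Each blob picks at most one of the edges leaving it, each with probability $1/\Gamma$. An edge of $H$ is \emph{selected} if both its blobs pick it. A selected edge receives one of $\rho$ colors at random.

An edge gets a given color with probability $p_0=1/(\Gamma^2\rho)$, and this event depends on fewer than $2\Gamma$ others. So a cut of size $s$ has fewer than $p_0s/2$ edges of this color with probability at most $2\exp(-p_0^2s/(4\Gamma))$. There are $n^{O(a)}$ cuts of size at most $a$ times the minimum \cite{Karger}, and the minimum is at least $\sqrt q$. Hence every color retains a $p_0/2$ fraction of every cut.

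\paragraph{Routing in $H$.}
Let $\varepsilon=p_0/(\beta\log^2n)$, and consider pairs as in the lemma. Any cut of $H$ of size $s$ separates at most $\varepsilon\beta s$ of them. The flow--cut gap is $O(\log n)$ \cite{LLR}. So the pairs are fractionally routable with edge congestion $1$ within any single color.

Chuzhoy \cite{Chuzhoy} shows that if $k$ pairs are fractionally routable with edge congestion $1$, then $\Omega(k/(\log^{23.5}k\log\log k))$ of them can be efficiently routed with edge congestion $14$. Apply this to the remaining pairs in each color in turn. After $\rho$ colors all pairs are routed, and each selected edge is used at most $14$ times.

\paragraph{Lifting to $G$.}
Each blob contains at most one end of a pair and is incident to at most one selected edge. Whenever a route visits a node of $H$, we go from its entry vertex through the blob and along the ramp to a pad. We do the same from its exit vertex. This uses each blob and each ramp $O(1)$ times.

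It remains to join pairs of pads inside each hub, where each pad is in $O(1)$ pairs. For each pair, choose a uniform vertex in each of the two pads, and a uniform vertex $u$ of the hub. From both pad vertices, run the lazy walk for $z_0$ steps, conditioned to end at $u$.

The starting mass is $O(1/z_0)$ per vertex, the walk is doubly stochastic, and the conditioning costs a factor of $2$. So each vertex has expected load $O(1)$. Fact~\ref{fact:lll}(b) gives congestion $O(\lambda)$, and connecting inside the pads adds $O(1)$.
\end{proof}

\subsection{Rounding and Repair}

We now round the flow so that the errors form a demand covered by Lemma~\ref{lem:backbone}. Set
\[
D_1=\lceil\log^2n\rceil,\qquad R=2D_1z',\qquad K_1=RD_1^2,\qquad
\varepsilon_1=\frac{\varepsilon}{4D_1},\qquad \Lambda=\left\lceil\frac{2K_1^2D_1}{\varepsilon_1}\right\rceil .
\]

\paragraph{Candidates.}
Sample $D=\Theta(\log n)$ paths per commodity. If at least half of the samples of a commodity have at most $2R$ vertices, route it by Fact~\ref{fact:lll}(b). Every other commodity retains its long samples.

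Apply Fact~\ref{fact:lll}(b) to the first $R$ and last $R$ vertices of the long samples. This gives each remaining commodity two \emph{stubs}, which are paths on $R$ vertices starting at $s_i$ and at $t_i$. The stubs have congestion $O(\kappa+\lambda)$.

A \emph{candidate} is a vertex sequence that consists of the reversed stub at $s_i$, a long sample, and the stub at $t_i$. The positions of the sample are its \emph{main} positions. Over all candidates, each vertex occupies at most $D_1$ positions.

A \emph{window} is a set of at most $2R$ consecutive positions of a candidate. It is \emph{$S$-mixed} if it has vertices both inside and outside $S$. For $S\in\mathcal S$, let $N(S)$ be the set of vertices in $S$-mixed windows.

Each edge is traversed at most $2D_1$ times, and an $S$-mixed window contains a traversal of $\delta(S)$. Each edge lies in $O(\log n)$ of the sets $\delta(S)$. Therefore
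\begin{equation}\label{eq:N}
|N(S)|\le K_1|\delta(S)|,\qquad\text{and each vertex lies in at most $K_1$ sets $N(S)$.}
\end{equation}

\paragraph{Thinning.}
We first limit the influence of any one commodity on $N(S)$. Process every candidate and every $S\in\mathcal S$ in turn. Suppose more than $2\Lambda$ surviving main positions hold vertices of $N(S)$. Choose one of the first $\Lambda$ and one of the last $\Lambda$ of them uniformly at random. \emph{Mark} these two, and delete all positions strictly between them.

Afterwards, each candidate has at most $2\Lambda$ main positions in each $N(S)$. The deleted intervals are nested or disjoint. So each maximal one lies between two marks chosen together, and we call this pair of marks a \emph{jump}.

\begin{lemma}\label{lem:jump}
If $S\in\mathcal S$ separates the two vertices of a jump, then one of them is in $N(S)$.
\end{lemma}

\begin{proof}
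Let the jump be chosen for $S_0$, with vertices $v_1\in S$ and $v_2\notin S$. Each $v_j$ lies in an $S_0$-mixed window $W_j$. Suppose neither window is $S$-mixed. Then $W_1$ lies in $S$, so $S$ meets both $S_0$ and its complement. By laminarity, $S_0\subseteq S$. But $W_2$ meets $S_0$ and is disjoint from $S$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:marks}
For every $S\in\mathcal S$, at most $2\varepsilon_1|\delta(S)|$ marks lie in $N(S)$.
\end{lemma}

\begin{proof}
Consider a mark chosen on a given candidate for a set $S_0$. Given the past, it lies in $N(S)$ with probability at most $1/\Lambda$ times the number of positions of this candidate in $N(S_0)\cap N(S)$. By \eqref{eq:N}, these probabilities sum to at most $2|N(S)|D_1K_1/\Lambda\le\varepsilon_1|\delta(S)|$. Since $|\delta(S)|\ge\sqrt q$, the Chernoff bound for adapted indicators applies.
\end{proof}

\paragraph{Rounding.}
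Fix the outcome of thinning. Each commodity now chooses one of its candidates uniformly and independently. A vertex is \emph{overloaded} if it occupies more than $K$ surviving main positions of chosen candidates. The expected number of such positions is $O(\kappa)$, and each commodity contributes at most one. So for some $K=O(\kappa+\lambda)$, a vertex is overloaded with probability at most $\varepsilon_1/K_1$.

\begin{lemma}\label{lem:over}
For every $S\in\mathcal S$, at most $2\varepsilon_1|\delta(S)|$ vertices of $N(S)$ are overloaded.
\end{lemma}

\begin{proof}
The expected number is at most $\varepsilon_1|\delta(S)|$. The event for a vertex depends on at most $D_1$ commodities. By thinning, each of them affects at most $2\Lambda D_1$ vertices of $N(S)$. Janson's inequality bounds the failure probability by
\[
2\exp\left(-\frac{2\varepsilon_1^2|\delta(S)|}{K_1(2\Lambda D_1^2+1)}\right),
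\]
which is at most $n^{-C}$ because $|\delta(S)|\ge\sqrt q$.
\end{proof}

\paragraph{Repair.}
Delete the main positions of overloaded vertices from the chosen candidates. Each chosen candidate falls into \emph{runs}, which are maximal sets of consecutive surviving positions. Discard the runs with fewer than $R$ positions. The first and last runs contain the stubs, so they remain, and they contain $s_i$ and $t_i$. The remaining runs have congestion $O(\kappa+\lambda)$.

Between each two consecutive remaining runs we create a \emph{request}. It joins one of the last $R$ positions of the earlier run to one of the first $R$ positions of the later run.

To choose these positions, spread each end evenly over its $R$ options. A position serves at most two ends, and a blob holds at most $D_1z'$ positions. So each blob receives at most $2D_1z'/R=1$. By integrality of bipartite matching, we can place all ends in distinct blobs.

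\begin{lemma}\label{lem:sparse}
Each $S\in\mathcal S$ separates at most $\varepsilon|\delta(S)|$ requests.
\end{lemma}

\begin{proof}
Call a position \emph{special} if it is a mark or was deleted for overload. The \emph{stretch} of a request extends from the last position of its earlier run to the first position of its later run, inclusive. Stretches are disjoint. We show that if $S$ separates a request, then its stretch contains a special position whose vertex is in $N(S)$.

Follow the thinned candidate from one end of the request to the other. Some step crosses $S$. If this step is a jump, apply Lemma~\ref{lem:jump}. If one of its two positions was deleted for overload, that position is as required.

Otherwise the step lies in a discarded run, or within the $R$ positions of a remaining run that are next to the stretch. The end of such a run that lies in the stretch is a mark, or is next to a position deleted for overload. In both cases, a special position of the stretch shares a window with the step. This window is $S$-mixed.

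By Lemmas~\ref{lem:marks} and~\ref{lem:over}, the number of special positions in $N(S)$ is at most $2\varepsilon_1(1+D_1)|\delta(S)|\le\varepsilon|\delta(S)|$.
\end{proof}

Route the requests by Lemma~\ref{lem:backbone}. For each commodity, its remaining runs and the walks of its requests form a connected subgraph that contains $s_i$ and $t_i$. Choose a path in this subgraph. The total congestion is $O(\kappa+\lambda)$, which proves Theorem~\ref{thm:core}. \qed

\section{Open Questions}

\paragraph{The exact overhead.}
In the locally expanding case our loss is only additive $O(\log\log n)$, up to a constant factor. The higher powers of $\log\log n$ come from routing through sets with small boundary, and from the passes.

\begin{conjecture}
Vertex-capacitated routing in undirected graphs has overhead $O(\log\log n/\log\log\log n)$.
\end{conjecture}

\paragraph{Large capacities.}
Randomized rounding loses only a factor $1+\epsilon$ once all capacities are $\Omega(\epsilon^{-2}\log n)$. Do capacities of $\poly(\log\log n/\epsilon)$ suffice in undirected graphs?

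\paragraph{Multicast and symmetric demands.}
With edge capacities, can the same overhead be achieved when each commodity needs a Steiner tree? In directed graphs, does it help if each pair must be routed in both directions?

\appendix
\section{Proofs of the Preliminary Results}\label{app}

\begin{proof}[Proof of Fact~\ref{fact:lll}]
Part (a) is the Chernoff bound. For (b), choose uniformly among the samples from (a). An element is chosen more than $K\ge12\kappa$ times with probability at most $2^{-K}$. This event depends on at most $2\kappa D^2\ell$ others. Apply the constructive local lemma \cite{MT}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dec}]
Let $\psi'=1/(C\log(aM+2))$ for a large constant $C$. In each current component $U$, run an approximation algorithm for the sparsest vertex cut with respect to $A_U$ \cite{LR,FHL}. Its ratio is logarithmic in the size of the support of $A_U$.

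Suppose it finds a separation $(X,Z',Y)$ with $|Z'|<\psi's$, where $s=A_U(X\cup Z')\le A_U(Y\cup Z')$. Then remove $Z'$, and charge $|Z'|$ evenly to the weight in $X\cup Z'$. When no such separation is found, every component is $\Omega(\psi'/\log(aM+2))$-linked.

A removal creates at most $4\psi's$ new weight. So no new component is heavier than $U$, and those inside $X$ weigh at most $\frac23A_U(U)$. Positive weights are at least $1/M$, so each unit of weight is charged $O(\log(aM+2))$ times. The total weight that ever exists is at most $a+4|Z|$. Hence $|Z|\le O(1/C)\cdot(a+4|Z|)$, which gives $|Z|\le a$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:group}]
If $A(U)<1$, use one group. This works because $G[U]$ is connected. Otherwise we use a local search in the spirit of \cite{FR}.

Maintain a partition of $U$ into trees $P_1,\dots,P_k$ of weight at least $1$, starting from a spanning tree. If deleting a tree edge leaves two trees of weight at least $1$, delete it.

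Suppose there is no such edge, and call a tree \emph{big} if it weighs at least $3$. Orient the edges of a big tree towards their heavier side, and take a sink. This is a \emph{center}, whose removal leaves \emph{branches} of weight less than $1$. A \emph{clump} is a component of the subgraph of $G$ induced by all branches of big trees. We use two further moves, in this order of priority.
\begin{enumerate}
\item If a clump weighs at least $1$, detach a connected union of its branches of weight in $[1,2)$, and make it a new tree.
\item Suppose a clump is adjacent to a tree that is not big, and contains a branch of positive weight from a tree of weight more than $4$. Detach the whole clump and attach it to the former tree.
\end{enumerate}
All trees keep weight at least $1$. Deleting an edge and move 1 increase $k$ and do not increase $\sum_j\max\{0,A(P_j)-4\}$. Move 2 keeps $k$ and decreases this sum by at least $1/M$. So the search stops in polynomial time, and then all clumps weigh less than $1$.

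Call a clump \emph{closed} if all its outside neighbors are centers. In a tree of weight more than $4$, every branch of positive weight lies in a closed clump.

Consider a nonempty family of closed clumps, with total weight $W$ and neighborhood $Z'$. Then $Z'\neq\emptyset$. If $W\ge3$, the family splits into two subfamilies of weight at least $W/3$, which $Z'$ separates. In either case $W\le3|Z'|/\psi$. By Hall's theorem and the rounding of \cite{LST}, we can assign each closed clump to an adjacent center, so that each center receives weight at most $3/\psi+1$.

If $P_j$ is not big, let $G_j=P_j$. Otherwise let $G_j$ consist of the center, the branches of $P_j$ outside closed clumps, and the clumps assigned to the center. Linkedness gives $A(v)\le1/\psi$ for every $v$, so $A(G_j)=O(1/\psi)$. The $G_j$ partition $U$, there are at most $A(U)$ of them, and each $G_j\cup P_j$ is connected.

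Let $B$ give each group weight at most $L$, and let $(X,Z,Y)$ be a separation. At most $2|Z|$ of the sets $G_j\cup P_j$ meet $Z$. Each of the others lies within $X$ or within $Y$, and its tree $P_j$ weighs at least $1$. So $B(X\cup Z)\le L(2|Z|+A(X))$, and likewise for $Y$. The smaller of these two bounds is at most $3L|Z|/\psi$.
\end{proof}

\end{document}
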